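\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\title[Global coordinates by boundary control]{Boundary control of elliptic solutions to obtain global coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that boundary conditions can be chosen so that $n$ solutions of a second-order elliptic equation map a bounded domain of $\R^n$ diffeomorphically onto its image. This holds: (i) for every operator with smooth real coefficients when $n\geq32$, so that every Riemannian metric on a closed ball of such a dimension has global harmonic coordinates; and (ii) for every smooth scalar conductivity when $n\geq4$. No smallness, curvature or convexity assumption is made. For scalar conductivities in dimension three we obtain an embedding by four solutions, and leave open whether three suffice.

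The solutions are exponentially growing and oscillatory. For general operators they are modeled on Jacobi theta functions, whose parameters are first made part of a global coordinate system. The many sheets of the resulting map are then separated by an explicit thickening.
\end{abstract}

\maketitle

\section{Introduction}

Reconstruction formulas in hybrid medical imaging apply only where certain solutions of a second-order elliptic equation are nondegenerate; see, e.g., \cite{AN2,BU,MB}. The available control is the boundary condition. Bal and Courdurier \cite{BC} construct boundary conditions for which the gradients of $n$ solutions form a basis near finitely many prescribed points. The strongest property of this kind is that $n$ solutions form a coordinate system on the whole domain. Such \emph{global harmonic coordinates} are also used in numerical homogenization \cite{OZ} and as a gauge in the anisotropic Calder\'on problem \cite{Lin,MS}.

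On a simply connected planar domain they exist, by extensions of the Rad\'o--Kneser--Choquet theorem \cite{AN1,BaMN}. That theorem fails in higher dimensions \cite{Lau}, and the boundary conditions can no longer be chosen independently of the coefficients \cite{ABD,BrMN,Cap}. For $n\geq3$, harmonic coordinates are known to exist locally \cite{DK} and for metrics close to the Euclidean one; see, e.g., \cite{Graf}. For a general metric, Greene and Wu \cite{GW} obtain an embedding by $2n+1$ harmonic functions, and Alberti and Capdeboscq \cite{AC} show that $2n$ solutions give a Jacobian of full rank. The closest result for scalar conductivities is due to Monard and Bal \cite{MB}: when $n$ is even, complex geometric optics (CGO) solutions provide $n$ solutions with nonvanishing Jacobian. Their map winds many times and is not injective.

This paper proves that global harmonic coordinates exist for all smooth real elliptic operators when $n\geq32$, and for all smooth scalar conductivities when $n\geq4$. To our knowledge, these are the first existence results in dimension $n\geq3$ that require no smallness or special structure of the metric in the first case, or of the conductivity in the second.

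Several ingredients are classical. Gaussian quasimodes and Carleman estimates go back to H\"ormander \cite{Hor}, and CGO solutions with holomorphic amplitudes are those of \cite{DKSU,SU}. Controlling derivatives by small rapid oscillations, and replacing the components of a map successively, are ideas from the work of Nash, Gromov and Eliashberg; see \cite{Gro}. Lattice sums of Gaussians are in the spirit of Donaldson \cite{Don}.

Section \ref{sec:description} states the problem and outlines the method, and Section \ref{Main} gives the results. Section \ref{Aspects} explains on a model why the obvious construction fails and how it is repaired. The proofs are in Section \ref{Proofs}. Section \ref{Extensions} treats dimension three and the stability of the boundary conditions, and lists the cases left open.

\section{Description of the Problem and Formulation of the Method}\label{sec:description}

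Let $X\subset\R^n$ be a bounded domain and let
\[
L=\gamma^{ij}\partial_i\partial_j+b^j\partial_j+b^0
\]
be elliptic. We look for boundary conditions $f_1,\dots,f_n$ and solutions of
\[
\begin{cases}Lu_j=0&\textnormal{ in }X\\ u_j=f_j&\textnormal{ on }\partial X\end{cases}
\]
such that $U=(u_1,\dots,u_n)$ is a diffeomorphism of $\overline X$ onto its image. We construct $U$ in a neighborhood of $\overline X$ and take the $f_j$ to be its traces.

For a general $L$, we start from any global coordinates and replace $32$ of them by solutions, leaving the others unchanged. This takes three steps.
\begin{enumerate}
\item We find a family of complex phases that solve the eikonal equation to first order on a family of hypersurfaces. The phases are described by six real functions, and we arrange that these belong to a global coordinate system.
\item We sum the corresponding waves over equally spaced hypersurfaces. The sums are theta functions of the six coordinates. Their products with arbitrary smooth functions are close to exact solutions.
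\item We combine such products at three nearby frequencies into an injective map.
\end{enumerate}
The replacement is then repeated until every coordinate is a solution. For scalar conductivities an exact linear phase is available, and a shorter argument works in much lower dimension.

\section{Notation, Framework and Main Results}\label{Main}

\subsection{Notation}
An \emph{embedding} of a compact set $K$ is a smooth map, defined near $K$, that is injective on $K$ and has injective differential at each point of $K$. It then embeds a neighborhood of $K$. Any map sufficiently close to it in $C^1$ on a neighborhood of $K$ is also an embedding of $K$. An embedding of $K\subset\R^n$ into $\R^n$ is called a \emph{coordinate system} on $K$. A complex function counts as two real ones.

For complex covectors, $\langle\xi,\xi'\rangle=\gamma^{ij}\xi_i\xi'_j$ is the bilinear extension of the principal symbol. We call $\xi$ \emph{null} if $\langle\xi,\xi\rangle=0$. The letter $N$ is a large parameter and $h=N^{-1/2}$. The constants $c,C>0$ do not depend on $N$.

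\subsection{Hypotheses}
The set $K\subset\R^n$ is compact, for instance $K=\overline X$. The coefficients of $L$ are real and smooth near $K$, and $(\gamma^{ij})$ is symmetric and positive definite. No sign is imposed on $b^0$. A \emph{solution} is a smooth function $u$ with $Lu=0$ near $K$.

\subsection{Main Results}

\begin{theorem}\label{general}
If $n\geq32$, there are real solutions $u_1,\dots,u_n$ that form a coordinate system on $K$.
\end{theorem}

\begin{theorem}\label{scalar}
Let $L=\nabla\cdot\gamma\nabla+b^0$ with $\gamma>0$ scalar. If $n\geq4$, there are real solutions $u_1,\dots,u_n$ that form a coordinate system on $K$.
\end{theorem}

Applying these to the Laplace--Beltrami operator gives the following.

\begin{corollary}
A smooth compact Riemannian manifold with boundary, of dimension $n\geq32$, has global harmonic coordinates if and only if it embeds smoothly in $\R^n$. For $n\geq4$, every smooth metric conformal to the Euclidean one on a compact smooth domain of $\R^n$ has global harmonic coordinates.
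\end{corollary}

Theorem \ref{general} follows from the next three results, which are the three steps of Section \ref{sec:description}. In them, $n\geq32$ and $x''=(x_{33},\dots,x_n)$.

\begin{theorem}\label{phases}
Near $K$ there are smooth real functions $\phi,\chi,p,y$, a smooth complex function $T$ with $\re T>0$, and a smooth map $z$ into $\R^{26}$, with the following properties.
\begin{enumerate}
\item[(a)] $(\phi,\chi,p,y,T,z,x'')$ is a coordinate system on $K$.
\item[(b)] The covector $\zeta=d\phi+i(d\chi-p\,dy)$ satisfies
\[
\langle\zeta,\zeta\rangle=0,\qquad \langle\zeta,i\,dp+T\,dy\rangle=0,\qquad \langle\zeta,dy\rangle\neq0 .
\]
\item[(c)] In the Riemannian metric $(\gamma^{ij})^{-1}$,
\[
\nabla^2\phi(\nabla\phi,\nabla\phi)+\nabla^2\phi(\xi,\xi)>0\quad\textnormal{if }\xi\perp\nabla\phi\textnormal{ and }|\xi|=|\nabla\phi| .
\]
\end{enumerate}
\end{theorem}

We fix a bounded open set $\Omega\supset K$ on whose closure (a), (b) and (c) hold, and a compact neighborhood $K'\subset\Omega$ of $K$.

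\begin{Def}\label{def}
For $P,Y\in\R$ and $\re T>0$, let $\Xi(P,Y,T)\in\C^4$ have the components
\[
\Xi_{jl}=\sum_{k\in\Z+j/2}e^{\pi ilk}\exp\Big(iP(k-Y)-\tfrac12T(k-Y)^2\Big),\qquad j,l\in\{0,1\},
\]
and let
\[
\Theta_N=e^{N(\phi+i\chi)}\,\Xi(\sqrt N\,p,\sqrt N\,y,T).
\]
In the coordinates of Theorem \ref{phases}, consider the vector fields
\begin{equation}\label{fields}
N^{-1}\partial_\phi,\quad N^{-1}\partial_\chi,\quad h\partial_p,\quad h(\partial_y+p\partial_\chi),\quad \partial_{\re T},\quad\partial_{\im T},\quad\partial_{z_1},\dots,\partial_{z_{26}} .
\end{equation}
We write $F=\OO(\rho)$ if $F$ and its derivatives along these fields are bounded by $C\rho$ on $K'$. The meaning is unchanged if $N$ is replaced by a number in $[N,2N]$.
\end{Def}

\begin{theorem}\label{solutions}
Let $M(x):\C^4\to\R^8$ be a real-linear map depending smoothly on $x\in\overline\Omega$. For large $N$ there is an $\R^8$-valued solution in $\Omega$ of the form
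\[
M\Theta_N+\OO(he^{N\phi}).
\]
\end{theorem}

\begin{theorem}\label{replace}
There are real solutions $u_1,\dots,u_{32}$ such that $(u_1,\dots,u_{32},x'')$ is a coordinate system on $K$.
\end{theorem}

\section{Some Aspects about the Construction}\label{Aspects}

This section is explanatory and is not used in the proofs. Consider the Laplacian on a bounded domain of $\C^2$, with coordinates $(\omega,t)$. The solutions that survive a change of the conductivity are the rapidly growing ones, and the obvious choice is
\[
(u_0,u_1)=(e^{N\omega},\,te^{N\omega}).
\]
This map is a local diffeomorphism. It identifies $\omega$ with $\omega+2\pi i/N$, and so has about $N$ sheets. Now take instead
\[
(u_0,u_1)=\big(e^{N\omega},\,(\omega+t/N)e^{N\omega}\big).
\]
Since $e^t=e^{Nu_1/u_0}/u_0$, this map is injective on $\{|\im t|<\pi\}$. The variable $\omega$ in the amplitude tells the sheets apart, and $t$ thickens each sheet by less than the distance to the next.

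The thickening is very thin, so the errors must vary very little in the direction $\im t$. For a scalar conductivity this is a consequence of two facts. The leading amplitude $\gamma^{-1/2}$ is real, and the first correction cancels in the quotient $u_1/u_0$.

For a general operator no exact complex phase need exist, and the coefficients enter the solutions at leading order. However, they enter only through the six real functions $\phi,\chi,p,y,T$. By Theorem \ref{phases}, there are $26$ directions along which $\Theta_N$ is exactly constant, and we thicken in those directions.

The number $32$ comes from four blocks of eight solutions. For fixed $T$, the vector $\Theta_N$ lies on the cone over an elliptic curve in $\C^4$, and the first block fills a tubular neighborhood of this cone. One block records $T,\chi,p,y$ with low precision. Two more, at slightly different frequencies, improve that precision as a vernier scale does.

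\section{Proofs and Intermediate Results}\label{Proofs}

\subsection{Proof of Theorem \ref{phases}}
We begin with a lemma on rapidly oscillating maps.

\begin{lemma}\label{fast}
Let $F(x,\theta,\delta)$ be smooth near $K\times(\R/2\pi\Z)\times\{0\}$, and suppose that one of its components is $x_j$. If $F(\cdot,\theta,0)$ is an embedding of $K$ for every $\theta$, then so is $x\mapsto F(x,x_j/\delta,\delta)$ for small $\delta>0$.
\end{lemma}

\begin{proof}
The map $(x,\theta)\mapsto(F,\theta)$ embeds $K\times(\R/2\pi\Z)$ when $\delta=0$, hence also when $\delta$ is small. Restrict it to the graph $\theta=x_j/\delta$. The last component is then a function of the component $x_j$ and may be dropped.
\end{proof}

Let $y,\psi$ be real functions with independent differentials. There is a unique
\[
\mu=\lambda+i\beta,\qquad\beta>0,
\]
such that $d\psi-\mu\,dy$ is null, and it is a simple root of this quadratic equation. Define the complex vector field
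\[
Zf=\frac{\langle d\psi-\mu\,dy,df\rangle}{\langle d\psi-\mu\,dy,dy\rangle}.
\]
Note that $Zy=1$.

\begin{lemma}\label{normal}
There are $y$, $\psi$ and an $\R^{26}$-valued map $z$ such that
\[
(y,\psi,\mu,Z\mu,z,x'')
\]
is a coordinate system on $K$.
\end{lemma}

\begin{proof}
We start with $(y,\psi)=(x_1,x_2)$ and modify this pair three times. In each step the index $o$ marks the old quantities. We define a new pair $(y,\psi)$, keep the other coordinates, and call the resulting system $x$. It differs from the old system by $O(\delta)$, so $K$ stays in a fixed compact set, on which we apply Lemma \ref{fast}. Here $O(\delta^k)$ stands for $\delta^k$ times a smooth function of $(x,\theta,\delta)$ that is periodic in $\theta$. The letter $r$ denotes the coordinates not involved in the step, which always include $x''$.

\emph{Step 1: $\beta$ becomes a coordinate.}
Extend $(\gamma^{ij})$ to $\R^n$ so that it is constant outside a compact set. Then $\log\beta_o$ has a bounded gradient. Let $s=(x_3,x_4)$. Let $w(s)=\exp_0(Rs)$, where $\exp_0$ is the exponential map of the hyperbolic unit disc. This is a diffeomorphism that multiplies lengths by at least $R$. Write
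\[
\frac{e^{i\theta}+w(s)}{e^{i\theta}-w(s)}=\rho(\theta,s)+i\rho^*(\theta,s).
\]
The Poisson kernel $\rho$ is positive and has mean one in $\theta$. Keep $y$, and define $\psi$ by
\[
\psi_o=\delta\int_0^{\psi/\delta}\rho(\theta,s)\,d\theta .
\]
With $\theta=\psi/\delta$, we have $\psi_o=\psi+O(\delta)$ and $d\psi_o=\rho\,d\psi+O(\delta)$. Hence $\beta=\beta_o/\rho+O(\delta)$.

For fixed $\theta$, the map $w\mapsto\rho+i\rho^*$ is an isometry onto the hyperbolic right half-plane. The curves $\rho^*=\textnormal{const}$ are therefore geodesics, and $\log\rho$ is their arc length. For large $R$, the hyperbolic gradient of $\log\beta_o$, as a function of $w$, has norm less than one. Thus $\log\beta_o-\log\rho$ has a negative derivative along each of these geodesics, and $(y,\psi,\beta_o/\rho,\rho^*,r)$ is an embedding. By Lemma \ref{fast}, $(y,\psi,\beta,\rho^*,r)$ is a coordinate system for small $\delta$.

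\emph{Step 2: $\lambda$ becomes a coordinate.}
Let $s=(x_5,x_6)$, $\theta=y/\delta$ and
\[
f(\theta,s)=s_1\cos\theta+s_2\sin\theta .
\]
For each $\theta$, the map $s\mapsto(f,f_\theta)$ is an isometry of $\R^2$. Keep $y$, and define $\psi$ by $\psi_o=\psi+\delta Rf(\theta,s)$. Then
\[
\mu=\mu_o-Rf_\theta+O(\delta).
\]
At $\delta=0$, the map $(y,\psi,\beta,\lambda,f,r)$ equals $(y,\psi,\beta_o,\lambda_o-Rf_\theta,f,r)$. This is an embedding for each $\theta$ once $R$ exceeds the Lipschitz constant of $\lambda_o$. By Lemma \ref{fast}, $(y,\psi,\mu,f,r)$ is a coordinate system for small $\delta$.

\emph{Step 3: $Z\mu$ becomes a coordinate.}
Let $s=(x_7,x_8)$ and $s'=(x_9,x_{10})$. Define $y$ and $\psi$ by
\[
\psi_o=\psi+\delta^2Rf(\theta,s),\qquad y_o=y+\delta^2Rf(\theta,s'),\qquad\theta=y/\delta .
\]
Substituting in the null covector $d\psi_o-\mu_o\,dy_o$ gives
\[
\mu=\mu_o+\delta R\big(\mu_of_\theta(\theta,s')-f_\theta(\theta,s)\big)+O(\delta^2).
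\]
Since $Z=Z_o+O(\delta)$, $Z\theta=1/\delta$ and $f_{\theta\theta}=-f$,
\[
Z\mu=Z_o\mu_o+R\big(f(\theta,s)-\mu_of(\theta,s')\big)+O(\delta).
\]
As $\mu$ is not real, we can write $Z\mu=\nu_1+\nu_2\mu$ with $\nu_1,\nu_2$ real. At $\delta=0$,
\[
\nu_1=\nu_{1,o}+Rf(\theta,s),\qquad\nu_2=\nu_{2,o}-Rf(\theta,s').
\]
For large $R$ and then small $\delta$, the argument of Step 2 shows that
\[
\big(y,\psi,\mu,\nu_1,\nu_2,f_\theta(\theta,s),f_\theta(\theta,s'),r\big)
\]
is a coordinate system. We may replace $(\nu_1,\nu_2)$ by $Z\mu$.
\end{proof}

We now work in the coordinates of Lemma \ref{normal}.

\begin{lemma}\label{HJ}
For large $A$ there are smooth real functions $g,\ell$, defined on a fixed neighborhood of $K$, such that
\begin{equation}\label{null}
g\,dy+A^{-1}dg+i(d\psi-\ell\,dy)\quad\textnormal{is null}
\end{equation}
and $\mu_A:=\ell+ig$ tends to $\mu$ in $C^3$ as $A\to\infty$.
\end{lemma}

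\begin{proof}
Let $d'$ be the differential in the coordinates other than $y$. For a small real covector $q$ with no $dy$ component, let $\kappa(x,q)$ be the root near $\beta-i\lambda$ of the condition that $\kappa\,dy+q+i\,d\psi$ be null. It is smooth, and $\kappa(x,0)=\beta-i\lambda$. Let $\mathcal H(x,q)$ be a smooth compactly supported function that equals $\re\kappa$ for $x$ near $K$ and small $q$. We solve
\begin{equation}\label{eqg}
A^{-1}\partial_yg+g=\mathcal H(x,A^{-1}d'g),\qquad g=0\textnormal{ for }y\ll0,
\end{equation}
by the method of characteristics. The solution remains smooth as long as its $C^2$ norm is bounded.

Differentiating \eqref{eqg} in any of the variables, including $y$, gives for $|\alpha|\leq4$
\[
A^{-1}(\partial_y-\mathcal H_q\cdot d')\,\partial^\alpha g+\partial^\alpha g=R_\alpha .
\]
Here $R_\alpha$ is a polynomial of degree at most four, with bounded coefficients, in the quantities $A^{-1}\partial^{\alpha'}g$ with $|\alpha'|\leq4$. Integration along characteristics gives $|\partial^\alpha g|\leq\sup|R_\alpha|$. Hence the $C^4$ norm $m$ of $g$ on $\{y\leq y_0\}$ satisfies
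\[
m\leq C(1+m/A)^4,
\]
with $C$ independent of $A$ and $y_0$. By continuity in $y_0$, we get $m\leq16C$ whenever $A\geq32C$. So $g$ exists globally and is bounded in $C^4$.

By \eqref{eqg}, $g\to\beta$ in $C^3$ near $K$. Set $\ell=-\im\kappa(x,A^{-1}d'g)$. Then $\ell\to\lambda$ in $C^3$ and $g+A^{-1}\partial_yg-i\ell=\kappa$, which is \eqref{null}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{phases}}]
Set
\[
\phi=A^{-1}e^{Ay}g,\qquad\chi=e^{Ay}\psi,\qquad p=e^{Ay}(A\psi+\ell).
\]
Then $\zeta$ is $e^{Ay}$ times the covector in \eqref{null}, so it is null. Also, $e^{-Ay}\zeta\to i(d\psi-\mu\,dy)$ in $C^2$. For large $A$ it follows that $\langle\zeta,dy\rangle\neq0$, and the vector field
\[
Z_Af=\langle\zeta,df\rangle/\langle\zeta,dy\rangle
\]
tends to $Z$ in $C^2$. Defining $T=-iZ_Ap$ gives (b).

Pairing \eqref{null} with $\zeta$ yields $Z_A\psi=\ell+ig+iA^{-1}Z_Ag$. Therefore
\begin{equation}\label{T}
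iT=e^{Ay}\big(A^2\psi+2A\ell+iAg+Z_A\mu_A\big).
\end{equation}
In particular $\re T=e^{Ay}(Ag+\im Z_A\mu_A)$, which is positive for large $A$.

By Lemma \ref{normal} and $C^1$ convergence, $(y,\psi,\mu_A,Z_A\mu_A,z,x'')$ is a coordinate system for large $A$. By the definitions and \eqref{T}, $(y,\chi,\phi,p,T)$ is the image of $(y,\psi,g,\ell,Z_A\mu_A)$ under a triangular diffeomorphism. This proves (a).

Finally, $\phi=A^{-1}e^{A\tilde y}$, where $\tilde y=y+A^{-1}\log g$ tends to $y$ in $C^2$. The expression in (c) thus equals
\[
A^2\phi\,|\nabla\phi|^2\big(|\nabla\tilde y|^2+O(A^{-1})\big),
\]
which is positive for large $A$.
\end{proof}

\subsection{Proof of Theorem \ref{solutions}}
Since $L$ is real, it suffices to find, for a smooth complex function $f$ and a pair $(j,l)$, a complex solution of the form $f\Theta_{N,jl}+\OO(he^{N\phi})$. We have
\[
\Theta_{N,jl}=\sum_{k\in\Z+j/2}e^{\pi ilk}v_k,
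\]
where
\[
v_k=e^{N\Phi},\qquad\Phi=\phi+i\chi+ip\,h\eta-\tfrac12Th^2\eta^2,\qquad\eta=k-y/h .
\]
As $\re T\geq c$, we have $\sum_k|\eta|^m|v_k|\leq C_me^{N\phi}$ for every $m$.

At fixed $k$,
\[
d\Phi=\zeta+h\eta\,(i\,dp+T\,dy)-\tfrac12h^2\eta^2\,dT .
\]
By Theorem \ref{phases}(b), $\langle d\Phi,d\Phi\rangle$ is a polynomial in $h\eta$ that is divisible by $(h\eta)^2$. Consequently, for an amplitude $a(x,\eta)$,
\[
h^3v_k^{-1}L(v_ka)=-2\langle\zeta,dy\rangle\,\partial_\eta a+h\mathcal L_1a+h^2\mathcal L_2a+h^3\mathcal L_3a .
\]
The $\mathcal L_m$ are differential operators in $(x,\eta)$, independent of $h$ and $k$, whose coefficients are smooth in $x$ and polynomial in $\eta$. Take
\[
a=a_0+ha_1+\dots+h^{n+2}a_{n+2},\qquad a_0=f(x),
\]
and determine the $a_m$ successively, by integration in $\eta$, so that the terms of order $h,\dots,h^{n+2}$ vanish. Each $a_m$ is smooth in $x$ and polynomial in $\eta$. The function $\tilde u=\sum_ke^{\pi ilk}v_ka$ then satisfies
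\[
|L\tilde u|\leq Ch^ne^{N\phi}\quad\textnormal{in }\Omega .
\]

The fields \eqref{fields} multiply $v_k$ by $1$, $i$, $i\eta$, $T\eta$, $-\eta^2/2$, $-i\eta^2/2$ and $0$, respectively. Applied to $\eta$, or to a fixed smooth function, they give bounded functions. Hence
\begin{equation}\label{Obounds}
\Theta_N=\OO(e^{N\phi}),\qquad\tilde u-f\Theta_{N,jl}=\OO(he^{N\phi}).
\end{equation}

Under condition (c), H\"ormander's Carleman estimate \cite[Thm.~8.3.1]{Hor} states that, for large $N$,
\[
N^{3/2}\|e^{N\phi}v\|_{L^2}\leq C\|e^{N\phi}L^*v\|_{L^2},\qquad v\in C_0^\infty(\Omega).
\]
By duality there is an $r$ with $Lr=-L\tilde u$ in $\Omega$ and $\|e^{-N\phi}r\|_{L^2}\leq Ch^{n+3}$. It is smooth by elliptic regularity. On a ball of radius $1/N$ the weight is comparable to a constant. The interior elliptic estimate on such balls gives, on $K'$,
\[
|r|+N^{-1}|\nabla r|\leq C\big(N^{n/2}h^{n+3}+N^{-2}h^n\big)e^{N\phi}\leq Ch^3e^{N\phi}.
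\]
Thus $r=\OO(he^{N\phi})$, and $\tilde u+r$ is the required solution.\qed

\subsection{Proof of Theorem \ref{replace}}
We first collect the properties of $\Xi$. Let $\Xi'=-i\partial_P\Xi$, and let $[\Xi]$ be the class of $\Xi$ in $\C\mathbb P^3$.

\begin{lemma}\label{theta}
The vector $\Xi$ never vanishes and has the following properties.
\begin{enumerate}
\item[(i)] The map $(P,Y,T)\mapsto([\Xi],T)$ embeds
\[
(\R/4\pi\Z)\times(\R/2\Z)\times\{\re T>0\}.
\]
\item[(ii)] There are $4\times4$ matrices $B_1(T),B_2(T)$, smooth in $T$, such that
\[
\Xi,\quad\Xi',\quad\overline{B_1\Xi},\quad\overline{B_2\Xi}
\]
is a basis of $\C^4$. For $T$ in a compact set, the matrix of this basis and its inverse are bounded uniformly in $P$ and $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\tau=iT/2\pi$ and $w=P/2\pi-\tau Y$, we have
\[
\Xi_{jl}=e^{-iPY-TY^2/2}\,\vartheta_{jl}(w,\tau),
\]
where the $\vartheta_{jl}$ are Jacobi's four theta functions. We use the following classical facts \cite[Ch.~I, \S\S4--5]{Mum}. No two of the $\vartheta_{jl}$ have a common zero. The map
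\[
w\mapsto[\vartheta_{00}:\vartheta_{01}:\vartheta_{10}:\vartheta_{11}]
\]
embeds $\C/(2\Z+2\tau\Z)$. The numbers $e_0=\vartheta_{00}(0)^2$, $e_1=\vartheta_{01}(0)^2$ and $e_2=\vartheta_{10}(0)^2$ are nonzero and satisfy $e_0^2=e_1^2+e_2^2$. Finally,
\[
e_0\vartheta_{00}^2=e_1\vartheta_{01}^2+e_2\vartheta_{10}^2,\qquad e_0\vartheta_{11}^2=e_2\vartheta_{01}^2-e_1\vartheta_{10}^2 .
\]
The embedding property gives (i), and shows that $\Xi$ and $\Xi'$ are independent.

Set $B_1=\diag(e_0,-e_1,-e_2,0)$ and $B_2=\diag(0,e_2,-e_1,-e_0)$. Then $\Xi^tB_m\Xi=0$, and differentiation gives $(\Xi')^tB_m\Xi=0$. So $\overline{B_m\Xi}$ is orthogonal to $\Xi$ and $\Xi'$ for the Hermitian product. All $2\times2$ minors formed from the diagonals of $B_1$ and $B_2$ are nonzero, and at most one component of $\Xi$ vanishes. Hence $B_1\Xi$ and $B_2\Xi$ are independent, and the four vectors form a basis.

The shift $Y\to Y+2$ leaves $\Xi$ and $\Xi'$ unchanged. The shift $P\to P+4\pi$ multiplies both by $e^{-4\pi iY}$. The uniform bounds follow by compactness.
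\end{proof}

\subsubsection*{The solutions}
Identify $\C^4=\R^8$ with the octonions. All we use is that their product $*$ is real-bilinear, has a unit, and satisfies $|u*v|=|u||v|$. Split
\[
z=(z',z'',z^1,z^2)\in\C^2\times\R^6\times\R^8\times\R^8,
\]
and set
\[
\epsilon=N^{-2/5},\qquad N_0=N_3=N,\qquad N_1=N+N^{1/3},\qquad N_2=N+N^{2/3}.
\]
Then $h/\epsilon\to0$ and $N^{1/3}\epsilon\to0$. Define
\begin{align*}
G&=\big(T,\ (\chi,p,y,0,0,0)+\epsilon z''\big)\in\C\times\R^6=\R^8,\\
m_0&=\Theta_N+\epsilon\big(z_1'\,\overline{B_1(T)\Theta_N}+z_2'\,\overline{B_2(T)\Theta_N}\big),\\
m_j&=\Theta_{N_j}*(1+\epsilon z^j),\qquad j=1,2,\\
m_3&=m_0*G .
\end{align*}
Each $m_j$ has the form $M\Theta_{N_j}$, where $M$ is a polynomial in $\epsilon$ with fixed smooth coefficients. By Theorem \ref{solutions} and linearity, there are $\R^8$-valued solutions
\[
U_j=m_j+\OO(he^{N_j\phi}),\qquad j=0,1,2,3 .
\]
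We show that $(U_0,U_1,U_2,U_3,x'')$ is an embedding of $K$ for large $N$.

Since $|U_0|\geq ce^{N\phi}$, we can define $\widetilde G$ by $U_3=U_0*\widetilde G$. We have
\[
U_0*(\widetilde G-G)=(U_3-m_3)-(U_0-m_0)*G .
\]
With \eqref{Obounds}, this gives $\widetilde G=G+\OO(h)$. It suffices to prove that $(V,x'')$ is an embedding, where $V=(U_0,U_1,U_2,\widetilde G)$.

\subsubsection*{Local estimates}
Fix $x_0\in K$. The index $0$ on a coordinate denotes its value at $x_0$, and $\Delta$ denotes the difference from that value. All constants below are uniform in $x_0$. On the slice $\Delta x''=0$ we use the affine coordinates
\[
\xi=\big(N\Delta\phi,\ N(\Delta\chi-p_0\Delta y),\ \sqrt N\Delta p,\ \sqrt N\Delta y,\ \Delta T,\ \epsilon\Delta z\big)\in\R^{32}.
\]
With $\eta_0=k-\sqrt Ny_0$, the components of $e^{-N(\phi_0+i\chi_0)}\Theta_N$ are
\begin{equation}\label{local}
e^{\xi_1+i\xi_2}\sum_ke^{\pi ilk+i\sqrt Np_0\eta_0}\exp\Big(i\xi_3(\eta_0-\xi_4)-\tfrac12T(\eta_0-\xi_4)^2\Big).
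\end{equation}
The same formula holds with $N_j$ in place of $N$, after a bounded rescaling of $\xi_1,\dots,\xi_4$. Hence
\[
\mathcal M(\xi)=\big(e^{-N_0\phi_0}m_0,\ e^{-N_1\phi_0}m_1,\ e^{-N_2\phi_0}m_2,\ G\big)
\]
is defined by these formulas on a ball $|\xi|\leq c$, and has bounded $C^2$ norm there.

Up to terms of size $O(\epsilon)$, the differential $d\mathcal M(0)$ is block triangular, with uniformly invertible diagonal blocks:
\begin{itemize}
\item $dG$ determines the increments of $T$ and $\epsilon z''$.
\item The derivatives of \eqref{local} in $\xi_1,\dots,\xi_4$ at $0$ are $\Xi$, $i\Xi$, $i\Xi'$ and $T\Xi'$. Since $\re T\geq c$, Lemma \ref{theta}(ii) shows that $dm_0$ then determines the increments of $\xi_1,\dots,\xi_4$ and $\epsilon z'$.
\item For $j=1,2$, $dm_j$ then determines the increment of $\epsilon z^j$.
\end{itemize}
Thus $d\mathcal M(0)$ has a bounded inverse and, after decreasing $c$,
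\begin{equation}\label{lower}
|\mathcal M(\xi)-\mathcal M(0)|\geq c|\xi|\qquad\textnormal{for }|\xi|\leq c .
\end{equation}

Normalize $V$ by the same constants $e^{-N_j\phi_0}$, and write the result as $\mathcal M+\mathcal E$. At points of $K'$ in the slice with $|\xi|\leq c$, the derivatives in the first six variables $\xi_j$ are bounded combinations of the fields \eqref{fields}. The remaining derivatives are $\epsilon^{-1}\partial_z$. Therefore
\begin{equation}\label{error}
|\mathcal E|\leq Ch,\qquad|d_\xi\mathcal E|\leq Ch/\epsilon
\end{equation}
at these points. As $h/\epsilon\to0$, the differential of $(V,x'')$ at $x_0$ is invertible.

\subsubsection*{Separation of the sheets}
Suppose that $x\in K$ satisfies $\Delta x''=0$ and $V(x)=V(x_0)$. We claim that
\begin{equation}\label{claim}
|\xi(x)|\leq C\epsilon .
\end{equation}
Equality of the values of $\widetilde G$ gives
\begin{equation}\label{rough}
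|\Delta T|+|\Delta\chi|+|\Delta p|+|\Delta y|\leq C\epsilon .
\end{equation}
For $j=0,1,2$, we have $U_j=\Theta_{N_j}+O(\epsilon e^{N_j\phi})$, and $|\Theta_{N_j}|$ is comparable to $e^{N_j\phi}$. Equality of the values of $U_j$ thus gives
\begin{equation}\label{equal}
|\Theta_{N_j}(x)-\Theta_{N_j}(x_0)|\leq C\epsilon\,|\Theta_{N_j}(x_0)| .
\end{equation}
The inverse of the embedding in Lemma \ref{theta}(i) is Lipschitz on compact sets. So \eqref{rough} and \eqref{equal} imply
\[
\dist\big(\sqrt{N_j}\,\Delta p,\ 4\pi\Z\big)+\dist\big(\sqrt{N_j}\,\Delta y,\ 2\Z\big)\leq C\epsilon .
\]

We now use repeatedly that a number which is $o(1)$, and lies within $C\epsilon$ of a fixed lattice, is at most $C\epsilon$ in absolute value. Let $t$ be $\Delta p$ or $\Delta y$. Since $\sqrt{N_2}-\sqrt N\sim\frac12N^{1/6}$, the number $(\sqrt{N_2}-\sqrt N)t$ is $o(1)$ by \eqref{rough}. It lies within $C\epsilon$ of the corresponding lattice, so $|t|\leq C\epsilon N^{-1/6}$. Then $\sqrt N|t|\leq CN^{1/3}\epsilon=o(1)$, and therefore
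\[
|\xi_3|+|\xi_4|\leq C\epsilon .
\]

Next let $t=\Delta\chi-p_0\Delta y$. Inserting the bounds on $\xi_3$, $\xi_4$ and $\Delta T$ in \eqref{local}, and using \eqref{equal}, we obtain
\[
e^{N_j(\Delta\phi+it)}=1+O(\epsilon),\qquad j=0,1,2 .
\]
Hence $|\xi_1|\leq C\epsilon$, and each of the numbers
\[
N^{1/3}t=(N_1-N)t,\qquad N^{2/3}t=(N_2-N)t,\qquad Nt
\]
lies within $C\epsilon$ of $2\pi\Z$. By \eqref{rough}, $|t|\leq C\epsilon$. Since $N^{1/3}\epsilon\to0$, we get successively
\[
N^{1/3}|t|\leq C\epsilon,\qquad N^{2/3}|t|\leq C\epsilon,\qquad|\xi_2|=N|t|\leq C\epsilon .
\]
As $z$ is bounded on $K$, this proves \eqref{claim}.

\subsubsection*{Conclusion}
By \eqref{claim} and \eqref{lower},
\begin{equation}\label{final}
c|\xi(x)|\leq|\mathcal E(x)-\mathcal E(x_0)| .
\end{equation}
The first bound in \eqref{error} now gives $|\xi(x)|\leq Ch$, so $|\Delta z|\leq Ch/\epsilon\to0$. The segment from $0$ to $\xi(x)$ therefore corresponds to points of $K'$. Applying the second bound in \eqref{error} along this segment, \eqref{final} becomes
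\[
c|\xi(x)|\leq C(h/\epsilon)|\xi(x)| .
\]
For large $N$ this forces $\xi(x)=0$, that is, $x=x_0$.\qed

\subsection{Proof of Theorem \ref{general}}
The hypotheses on $L$ and $K$ are invariant under a change of coordinates on $K$, and so is the property of being a solution. By Theorem \ref{replace}, any $32$ members of a coordinate system can thus be replaced by solutions while the others are kept. After $\lceil n/32\rceil$ replacements, the last of which may overlap the previous ones, every member is a solution.\qed

\subsection{Proof of Theorem \ref{scalar}}
Extend $\gamma>0$ and $b^0$ smoothly to $\R^n$. The substitution $u=\gamma^{-1/2}v$ turns $Lu=0$ into $\Delta v=qv$, with $q$ real and smooth. In this subsection $\Delta$ is the Laplacian, $\omega=x_1+ix_2$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. We fix $r>0$ with $K\subset[-r,r]^n$ and set $B=[-r-1,r+1]^n$. The $O(\cdot)$ terms are measured in $C^1(B)$.

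\begin{lemma}\label{CGO}
Let $n\geq3$. There is a smooth function $Q$ with the following property. For each $a\in C^\infty(\R^n)$ with $\bar\partial a=0$, and for large $N$, there is a solution near $B$ of the form
\[
u[a]=\gamma^{-1/2}e^{N\omega}\Big(a+N^{-1}\big(Qa-\tfrac14\bar\omega\,\Delta a\big)+O(N^{-2})\Big).
\]
\end{lemma}

\begin{proof}
Work on a ball containing $B$ in its interior. We have
\[
e^{-N\omega}(\Delta-q)e^{N\omega}=4N\bar\partial+\Delta-q .
\]
Starting from $a_0=a$, solve $4\bar\partial a_{j+1}=(q-\Delta)a_j$ by a cutoff and the Cauchy transform in $\omega$. If $4\bar\partial Q=q$, we may take $a_1=Qa-\frac14\bar\omega\Delta a$, because $\bar\partial\Delta a=0$. The sum $\sum_{j\leq n+3}N^{-j}a_j$ leaves an error bounded by $CN^{-n-3}$.

By \cite{SU}, the conjugated operator has a right inverse on $L^2$ of the ball with norm at most $C/N$. We use it to remove the error. Interior estimates on balls of radius $1/N$ bound the correction in $C^1(B)$ with a loss of $N^{n/2+1}$, so the correction is $O(N^{-2})$.
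\end{proof}

The next lemma provides the extra real solution needed in odd dimensions.

\begin{lemma}\label{odd}
Let $n\geq5$. There are a real solution $w$ and smooth real functions $t_1,t_2$ of $(x_3,x_4,x_5)$ such that $(\omega,t_1,t_2,x_6,\dots,x_n,w)$ is a coordinate system on $K$.
\end{lemma}

\begin{proof}
Put $\alpha=Nx_3$, $\theta=Nx_4$ and $\sigma=1/(2r)$. Lemma \ref{CGO}, applied with $x_3+ix_4$ in place of $\omega$, gives a solution
\[
w=\gamma^{-1/2}e^\alpha\re\big(e^{i\theta}(1+O(N^{-1}))\big).
\]
For a large constant $M$, let
\[
t_1=e^{\alpha/M}\sin\theta,\qquad t_2=\theta+\sigma x_5 .
\]
Their differentials are independent, and both are annihilated by the vector field
\[
W=N^{-1}(M\cos\theta\,\partial_3-\sin\theta\,\partial_4)+\sigma^{-1}\sin\theta\,\partial_5 .
\]
Uniformly on $B$, as $N\to\infty$,
\[
\gamma^{1/2}e^{-\alpha}\,Ww=M\cos^2\theta+\sin^2\theta-\frac{\partial_5\log\gamma}{2\sigma}\sin\theta\cos\theta+o(1).
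\]
Choosing $M$ large and then $N$ large, we get $Ww>0$ on $B$. The differential of our map is therefore invertible. It remains to show that two points of $K$ with the same $\omega,t_1,t_2,x_6,\dots,x_n$ are joined by an orbit of $W$ inside $B$.

Since $t_2$ agrees at the two points, their values of $\theta$ differ by at most $1$. If $t_1=0$, both values lie in $\pi\Z$, so they coincide, and so do the values of $x_5$. The points then lie on a segment parallel to the $x_3$ axis, which is an orbit of $W$.

If $t_1\neq0$, both values of $\theta$ lie in one interval $(k\pi,(k+1)\pi)$. The points are joined by the orbit
\[
\alpha=M\log(t_1/\sin\theta),\qquad x_5=(t_2-\theta)/\sigma,
\]
along which $x_4$ and $x_5$ are monotone. Also $x_3$ is monotone, unless $\theta$ crosses the midpoint of the interval. In that case $|\sin\theta|\geq\cos1>\frac12$ along the arc, and $x_3$ varies by at most $M/N$. The arc thus stays in $B$.
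\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{scalar}}]
Write $n=2m+2$ or $n=2m+3$, with $m\geq1$. There is a coordinate system $(\omega,t_1,\dots,t_{2m},w)$ on $K$ in which the $t_j$ are smooth functions of $x_3,\dots,x_n$ alone and $w$ is a solution. For even $n$, we omit $w$ and take $t_j=x_{j+2}$. For odd $n$, we use Lemma \ref{odd}. We fix this system, so that $N$ is again a free parameter.

Choose $\sigma>0$ with $\sigma|t_2|\leq1$ on $B$. Choose $R$ larger than the Lipschitz constant of $\log\gamma$ on a neighborhood of $K$ in these coordinates. Then
\begin{equation}\label{limit}
\big(\omega,\ Rt_1+\tfrac12\log\gamma+i\sigma t_2,\ t_3,\dots,t_{2m},\ w\big)
\end{equation}
is a coordinate system on $K$. Define the complex solutions
\begin{gather*}
u_0=u[1],\qquad u_1=u[\omega]+N^{-1}u[Rt_1+i\sigma t_2],\\
u_j=u[t_{2j-1}+it_{2j}]\quad\textnormal{for }2\leq j\leq m,
\end{gather*}
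and let $H_j=u_j/u_0$. Since $\Delta\omega=0$, the terms containing $Q$ cancel and $u[\omega]/u[1]=\omega+O(N^{-2})$. Hence
\begin{gather*}
H_1=\omega+N^{-1}(Rt_1+i\sigma t_2)+O(N^{-2}),\\
H_j=t_{2j-1}+it_{2j}+O(N^{-1})\quad\textnormal{for }j\geq2 .
\end{gather*}
Moreover, $u_0=\exp\big(N\omega-\frac12\log\gamma+O(N^{-1})\big)$. It follows that
\begin{equation}\label{G}
e^{NH_1}/u_0=e^\Gamma,\qquad\Gamma=Rt_1+\tfrac12\log\gamma+i\sigma t_2+O(N^{-1}).
\end{equation}
For large $N$ we have $|\im\Gamma|<\pi$, so $\Gamma$ is the principal logarithm of the left side.

Thus $(H_1,\Gamma,H_2,\dots,H_m,w)$ is a smooth function of $U=(u_0,\dots,u_m,w)$. It converges in $C^1$ to \eqref{limit}, so it is an embedding of $K$ for large $N$. The same is then true of $U$, whose $n$ real components are solutions.
\end{proof}

\section{Extensions}\label{Extensions}

\subsection{Dimension Three}
One additional solution suffices for scalar conductivities. In fact the four solutions are needed only up to a common positive factor.

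\begin{theorem}\label{three}
Let $n=3$ and $L=\nabla\cdot\gamma\nabla+b^0$ with $\gamma>0$ scalar. There is a nowhere vanishing $\R^4$-valued solution $U$ such that $U/|U|$ embeds $K$ in $\mathbb S^3$. In particular, $U$ embeds $K$ in $\R^4$.
\end{theorem}

\begin{proof}
Choose $\sigma>0$ with $\sigma|x_3|\leq1$ on $B$. Let $U=(u_0,u_1)$, where
\[
u_0=u[1],\qquad u_1=u[\omega]+i\sigma N^{-1}u[x_3].
\]
As in \eqref{G}, the pair
\[
\big(u_1/u_0,\ \operatorname{Arg}(e^{Nu_1/u_0}/u_0)\big)
\]
converges in $C^1$ to $(\omega,\sigma x_3)$. It is a smooth function of $U/|U|$.
\end{proof}

\subsection{Open Sets of Boundary Conditions}
Suppose that $X$ has a smooth boundary and that the Dirichlet problem is uniquely solvable, as it is when $b^0\leq0$. By the Schauder estimates, the solution in $C^1(\overline X)$ depends continuously on the boundary condition in $C^{2,\alpha}(\partial X)$ and on the coefficients in $C^{0,\alpha}(\overline X)$. Under the assumptions of Theorem \ref{general} or Theorem \ref{scalar}, the boundary conditions that produce global coordinates therefore form a nonempty open set. Each of them also works for all nearby coefficients.

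\subsection{Remaining Cases}
We have not decided whether global harmonic coordinates always exist for scalar conductivities when $n=3$, or for general operators when $3\leq n\leq31$. The number $32$ comes from the proof, and we do not expect it to be optimal. The restriction $n\geq4$ appears harder to remove. The separation of sheets in Section \ref{Aspects} uses one direction to absorb $\log\gamma$ and another to carry the phase, in addition to the plane of $\omega$. Finally, our solutions vary exponentially in $N$ across the domain, so the results give no bound on the conditioning of the coordinates that would be useful in practice.

\begin{thebibliography}{99}

\bibitem{ABD} G.~S. Alberti, G.~Bal and M.~Di Cristo, \emph{Critical points for elliptic equations with prescribed boundary conditions}, Arch. Ration. Mech. Anal. 226 (2017).

\bibitem{AC} G.~S. Alberti and Y.~Capdeboscq, \emph{Combining the Runge approximation and the Whitney embedding theorem in hybrid imaging}, Int. Math. Res. Not. (2022); arXiv:1904.02081.

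\bibitem{AN1} G.~Alessandrini and V.~Nesi, \emph{Univalent $\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. 158 (2001).

\bibitem{AN2} G.~Alessandrini and V.~Nesi, \emph{Quantitative estimates on Jacobians for hybrid inverse problems}, arXiv:1501.03005.

\bibitem{BC} G.~Bal and M.~Courdurier, \emph{Boundary control of elliptic solutions to enforce local constraints}, J. Differential Equations 255 (2013).

\bibitem{BU} G.~Bal and G.~Uhlmann, \emph{Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{BaMN} P.~Bauman, A.~Marini and V.~Nesi, \emph{Univalent solutions of an elliptic system of partial differential equations arising in homogenization}, Indiana Univ. Math. J. 50 (2001).

\bibitem{BrMN} M.~Briane, G.~W. Milton and V.~Nesi, \emph{Change of sign of the corrector's determinant for homogenization in three-dimensional conductivity}, Arch. Ration. Mech. Anal. 173 (2004).

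\bibitem{Cap} Y.~Capdeboscq, \emph{On a counter-example to quantitative Jacobian bounds}, J. \'Ec. polytech. Math. 2 (2015), 171--178.

\bibitem{DK} D.~DeTurck and J.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{Don} S.~K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem{DKSU} D.~Dos Santos Ferreira, C.~E. Kenig, M.~Salo and G.~Uhlmann, \emph{Limiting Carleman weights and anisotropic inverse problems}, Invent. Math. 178 (2009).

\bibitem{Graf} O.~Graf, \emph{Stability of the Euclidean 3-ball under $L^2$-curvature pinching}, arXiv:2502.03823.

\bibitem{GW} R.~E. Greene and H.~Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier 25 (1975), 215--235.

\bibitem{Gro} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

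\bibitem{Hor} L.~H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

\bibitem{Lau} R.~S. Laugesen, \emph{Injectivity can fail for higher-dimensional harmonic extensions}, Complex Variables Theory Appl. 28 (1996).

\bibitem{Lin} Y.-H. Lin, \emph{The anisotropic Calder\'on problem: rigidity near the Euclidean metric}, arXiv:2609.17261.

\bibitem{MB} F.~Monard and G.~Bal, \emph{Inverse diffusion problems with redundant internal information}, Inverse Probl. Imaging 6 (2012); arXiv:1106.4277.

\bibitem{Mum} D.~Mumford, \emph{Tata Lectures on Theta I}, Birkh\"auser, 1983.

\bibitem{MS} S.~Mu\~noz-Thon and P.~Stefanov, \emph{Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem}, arXiv:2609.13400.

\bibitem{OZ} H.~Owhadi and L.~Zhang, \emph{Metric-based upscaling}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{SU} J.~Sylvester and G.~Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).

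\end{thebibliography}

\end{document}
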